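\documentclass[11pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\pa}{\partial}
\newcommand{\va}{\varepsilon}
\newcommand{\om}{\Omega}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{\textbf{Entire solutions of Monge-Amp\`ere equations\\ with unbounded singular sets}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We classify the convex solutions of $\det\nabla^2u=\mu$ in $\R^n$ for measures $\mu$ that may differ from Lebesgue measure by an infinite mass. If the total variation of $\mu-\ud x$ in $B_R$ is $o(R^{n/2})$, then the solutions modulo affine functions correspond bijectively to the positive definite matrices of determinant one. For $n\ge3$ this fails under the bound $O(R^{n/2})$. In every dimension $n\ge2$ the exponent $n/2$ is optimal, even when $\mu-\ud x$ consists of isolated point masses. The classification also holds under a weak averaging condition, which covers periodic measures, their lower dimensional perturbations, and the Poisson point process. In particular, we find all solutions with a singularity of constant strength along a line or any other affine subspace. The main tool is a uniqueness theorem that requires no regularity, positivity or doubling of the measure.
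\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\ge2$, and let $\mu$ be a nonnegative locally finite Borel measure on $\R^n$. By a \emph{solution} of
\begin{equation}\label{eq:main}
\det\nabla^2u=\mu\quad\mbox{in }\R^n
\end{equation}
we mean a convex function whose Monge-Amp\`ere measure $\M u(F)=|\pa u(F)|$ equals $\mu$. We write $\A$ for the set of symmetric positive definite $n\times n$ matrices of determinant one, and put $q_A(x)=\frac12x^tAx$ and $q=q_I$. Two functions are \emph{unimodular affine equivalent} if $u_1(x)=u_2(Tx+b)+\ell(x)$ with $\det T=1$ and $\ell$ affine.

When $\mu=\ud x$, the solutions of \eqref{eq:main} are the functions $q_A+\ell$ with $A\in\A$. This is the theorem of J\"orgens \cite{J1}, Calabi \cite{Ca} and Pogorelov \cite{P}, extended to generalized solutions by Caffarelli (see \cite{CL1}). Caffarelli and Li \cite{CL1} proved that solutions remain asymptotically quadratic when the right-hand side is changed on a bounded set. Jin and Xiong \cite{JX} showed that, for $n\ge3$, a solution with one singular point is unimodular affine equivalent to
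\[
\int_0^{|x|}(\tau^n+c)^{1/n}\,\ud\tau,\qquad c\ge0.
\]
They also described the space of solutions with finitely many singular points, and solved \eqref{eq:main} with any prescribed quadratic asymptote when $\mu-\ud x$ has bounded support. In the plane, the results on singular points are due to J\"orgens \cite{J2} and to G\'alvez, Mart\'inez and Mira \cite{GMM}.

For singular measures, the strongest extensions known to us are the following two. Jin, Tu and Xiong \cite{JTX2} classified the solutions when $n\ge3$ and $\mu-\ud x$ has \emph{finite} total variation. They showed that $u$ minus a quadratic polynomial tends to zero at infinity, and found the best constant in the bound for this difference. Jin, Li, Tran and Tu \cite{JLTT} classified the solutions for every nonzero \emph{periodic} measure, following Caffarelli-Li \cite{CL2} and Li-Lu \cite{LL}. For positive densities with some smoothness that approach a constant or a periodic function at infinity, see \cite{BLZ,LB,TZ}. None of these results applies to a singularity of constant strength along a whole line, or to an infinite row of equal point masses.

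In this paper we determine how much mass can be added to or removed from Lebesgue measure before the classification breaks down. We say that $\mu$ has the \emph{Liouville property} if there is $\gamma<2$ for which both of the following hold.
\begin{itemize}
\item[(a)] Every solution of \eqref{eq:main} satisfies, for some $A\in\A$,
\begin{equation}\label{eq:asym}
u(x)=q_A(x)+O(|x|^\gamma)\quad\mbox{as }|x|\to\infty.
\end{equation}
\item[(b)] For every $A\in\A$ there is a solution satisfying \eqref{eq:asym}, and any two such solutions differ by an affine function.
\end{itemize}
No growth condition is imposed on $u$ in (a). Let $B_R$ be the open ball of radius $R$ centered at the origin, and let
\[
m(R)=|\mu-\ud x|(B_R).
\]

\begin{thm}\label{thm:growth}
\begin{itemize}
\item[(i)] If $m(R)=o(R^{n/2})$ as $R\to\infty$, then $\mu$ has the Liouville property.
\item[(ii)] If $n\ge3$ and $m(R)=O(R^s)$ with $0\le s<n/2$, then for every solution there are $A\in\A$ and $b\in\R^n$ such that
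\[
u(x)=q_A(x)+b\cdot x+O(|x|^{2s/n}).
\]
For $s>0$, the remainder is in general not $o(|x|^{2s/n})$.
\end{itemize}
\end{thm}

For example, (i) classifies the solutions of $\det\nabla^2u=1+\sum_ia_i\delta_{P_i}$ whenever $\sum_{|P_i|<R}a_i=o(R^{n/2})$, however the points are placed. The case $m(R)=O(1)$, $n\ge 3$, is that of \cite{JTX2}, where the conclusion is more precise. The growth allowed in (i) is optimal.

\begin{thm}\label{thm:sharp}
\begin{itemize}
\item[(i)] For $n\ge3$ there is a measure $\mu\le\ud x$ with $m(R)=O(R^{n/2})$ for which \eqref{eq:main} has a solution satisfying $u(te_1)=|t|$ for all $t\in\R$.
\item[(ii)] For $n\ge2$ and $s>n/2$ there is a measure $\mu=\ud x+\sum_ia_i\delta_{P_i}$, with $a_i\ge0$, $|P_i|\to\infty$ and $m(R)=O(R^s)$, for which \eqref{eq:main} has a solution satisfying $u(te_1)=o(t^2)$ as $|t|\to\infty$.
\end{itemize}
\end{thm}

Much more mass is allowed if it is evenly spread. The next result extends the explicit classification of \cite{J2,JX}, which is the case $k=0$, from a point to an affine subspace of any dimension.

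\begin{thm}\label{thm:flat}
Let $V\subset\R^n$ be an affine subspace of dimension $k$, $0\le k\le n-1$, and let $a\ge0$. Every solution of
\[
\det\nabla^2u=1+a\,\mathcal H^k|_V\quad\mbox{in }\R^n
\]
is unimodular affine equivalent, for some $c\ge0$, to
\[
u_c(x',x'')=\frac12|x'|^2+\int_0^{|x''|}(\tau^{n-k}+c)^{\frac1{n-k}}\,\ud\tau,\qquad(x',x'')\in\R^k\times\R^{n-k}.
\]
\end{thm}

Theorems \ref{thm:growth} and \ref{thm:flat} come from one criterion, in which $\mu$ only has to be close to $\ud x$ in a weak sense. All ellipsoids in this paper are centered at the origin. For an ellipsoid $E=TB_1$, with $T$ linear and invertible, set $\mu_T(F)=\mu(TF)/|\det T|$ and
\[
D_\mu(E)=\sup\Big\{\Big|\int\zeta\,\ud\mu_T-\int\zeta\,\ud x\Big|:\ \mathrm{Lip}(\zeta)\le1,\ \zeta=0\mbox{ outside }B_1\Big\}.
\]
This number does not depend on the choice of $T$. Let $r(E)$ be the shortest semi-axis of $E$.

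\begin{thm}\label{thm:general}
The measure $\mu$ has the Liouville property if it satisfies the following two conditions.
\begin{itemize}
\item[(H1)] $D_\mu(B_R)=O(R^{-\alpha})$ as $R\to\infty$, for some $\alpha\in(0,1]$.
\item[(H2)] $D_\mu(E_j)\to0$ for every sequence of ellipsoids with $r(E_j)\to\infty$ and $\diam E_j=O(|E_j|^{2/n})$.
\end{itemize}
Part (b) of the Liouville property holds under (H1) alone.
\end{thm}

The measure in Theorem \ref{thm:sharp}(i) satisfies (H1), so (H2) cannot be dropped. We do not claim that a power rate is the weakest possible in (H1).

\begin{cor}\label{cor:examples}
\begin{itemize}
\item[(i)] Suppose there are $C,\sigma>0$ such that $|\mu(Y)-|Y||\le C|Y|^{1-\sigma}$ for all cubes $Y=z+[0,\rho)^n$ with $z\in\Z^n$ and $\rho\in\mathbb N$. Then $\mu$ has the Liouville property.
\item[(ii)] Let $\Pi=\sum_i\delta_{P_i}$ be a Poisson point process of intensity one, and let $0<t\le1$. Then almost surely $(1-t)\,\ud x+t\,\Pi$ has the Liouville property.
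\end{itemize}
\end{cor}

Part (i) applies to every $\Z^n$-periodic measure with unit mass per cell. Together with the existence of periodic solutions, this gives another proof of the Liouville theorem of \cite{JLTT}. It still applies after adding a bounded density on finitely many lines, rays or hyperplanes. It also applies to $\sum_{z\in\Z^n}\delta_{z+\xi_z}$ for arbitrary bounded displacements $\xi_z$. Concerning (ii), Goldman, Huesmann and Otto \cite{GHO1,GHO2} developed a large-scale regularity theory for optimal transport with rough data, and in \cite{GHO1} they constructed a locally optimal coupling between Lebesgue measure and the planar Poisson process. What (ii) adds is the classification of all solutions.

The main difficulty is uniqueness. The difference of two solutions with the same $A$ is not known to be bounded, so the comparison principle does not suffice. The Harnack inequality of Caffarelli and Guti\'errez \cite{CG} is not available either, because $\mu$ may vanish on open sets and have atoms. In \cite{JLTT} a substitute is obtained from periodicity. We show that no such structure is needed.

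\begin{thm}\label{thm:unique}
Let $u_0,u_1$ be convex functions in $\R^n$ with $\M u_0=\M u_1$. Suppose that $u_0=q_A+o(|x|^2)$ for some $A\in\A$, and that $u_1-u_0=O(|x|^\gamma)$ for some $\gamma<2$. Then $u_1-u_0$ is affine.
\end{thm}

The proof rests on an oscillation estimate for the linearized equation, Lemma \ref{lem:osc}. It combines Moser's logarithmic estimate \cite{Mo}, a Poincar\'e inequality in the Legendre variables, and a measure estimate of the type in \cite{CG,S}. Maldonado \cite{Ma} used this combination to prove a Harnack inequality for doubling Monge-Amp\`ere measures. Our observation is that it gives decay of oscillation using information at a single scale, with no covering argument and hence no doubling. We then use compactness in the manner of Avellaneda and Lin \cite{AL}. For the behavior at infinity we follow Caffarelli and Li \cite{CL1,CL2} in comparing $u$ with solutions of $\det\nabla^2v=1$ on its sublevel sets.

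Section \ref{sec:two} contains the proof of Theorem \ref{thm:unique}, and Section \ref{sec:global} that of Theorem \ref{thm:general}. In Section \ref{sec:sing} we deduce Theorem \ref{thm:growth}, Corollary \ref{cor:examples} and Theorem \ref{thm:flat}, and construct the examples of Theorem \ref{thm:sharp}.

\section{Two solutions with the same measure}\label{sec:two}

Unless otherwise stated, $c$ and $C$ are positive constants depending only on $n$. We write
\[
[w]_R=\inf_{\ell\ \mathrm{affine}}\|w-\ell\|_{L^\infty(B_R)}.
\]
This is a seminorm, and the infimum is attained when it is finite. We use the comparison principle and the following standard facts; see \cite{F,G}. Here $\om$ is a bounded convex domain, and functions on it are convex and continuous up to the boundary.
\begin{itemize}
\item[(M1)] Locally uniform convergence of convex functions implies weak convergence of their Monge-Amp\`ere measures.
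\item[(M2)] If $U\subset\om$ is open, $v\le\tilde v$ in $U$ and $v=\tilde v$ on $\pa U$, then $\M\tilde v(U)\le\M v(U)$.
\item[(M3)] (Alexandrov) If $v=0$ on $\pa\om$, then
\[
|v(x)|^n\le C(\diam\om)^{n-1}\dist(x,\pa\om)\,\M v(\om),\qquad |v(x)|^n\le C|\om|\,\M v(\om).
\]
\item[(M4)] The Dirichlet problem with a finite measure is uniquely solvable for constant boundary data, and on a ball for any continuous boundary data. On a ball, the solutions converge locally uniformly if the boundary data converge uniformly and the measures converge weakly with bounded mass. If the boundary data are smooth and the measure has a smooth positive density on the closed ball, the solution is smooth \cite{CNS}.
\item[(M5)] If $\om\subset B_1$, $\M v=\ud x$ and $v=0$ on $\pa\om$, then $v$ is smooth in $\om$. At distance at least $d$ from $\pa\om$ we have $C_d^{-1}I\le\nabla^2v\le C_dI$ and $|\nabla^3v|\le C_d$, where $C_d$ depends only on $n$ and $d$.
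\end{itemize}

\subsection{An oscillation estimate}

The next lemma assumes no upper or lower bound on $\det\nabla^2\phi$.

\begin{lem}\label{lem:osc}
Let $\phi\in C^\infty(\overline B_1)$ satisfy $\nabla^2\phi>0$ and $|\phi-q|\le2^{-10}$, and let $\Phi=\cof\nabla^2\phi$. Let $a=(a^{ij})$ be a smooth symmetric matrix field with
\[
\pa_ia^{ij}=0,\qquad2^{-n}\Phi\le a\le2^n\Phi.
\]
If $w\in C^\infty(\overline B_1)$ and $a^{ij}\pa_{ij}w=0$, then
\[
\osc_{B_{1/16}}w\le(1-c)\osc_{B_1}w.
\]
\end{lem}

\begin{proof}
For $x\in B_{3/4}$, $|e|=1$ and $t=1/16$, convexity gives
\[
\nabla\phi(x)\cdot e\le\frac{\phi(x+te)-\phi(x)}t\le x\cdot e+\frac1{16}.
\]
Thus $|\nabla\phi(x)-x|\le1/16$ in $B_{3/4}$, and $\nabla\phi(B_{3/8})\subset B_{1/2}$. Also, for $|y|\le1/2$ the minimum of $\phi(x)-y\cdot x$ over $\overline B_{5/8}$ is attained in the interior. Hence $\Psi=(\nabla\phi)^{-1}$ is a smooth map from $\overline B_{1/2}$ into $B_{5/8}$, with $\nabla\Psi=(\nabla^2\phi)^{-1}\circ\Psi$.

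We may assume that $\inf_{B_1}w=0$ and $\sup_{B_1}w=1$. Replacing $w$ by $1-w$ if necessary, we may also assume that $w\circ\Psi\ge1/2$ on at least half of $B_{1/2}$. It suffices to show that $w\ge c$ in $B_{1/16}$. We add to $w$ a positive constant, which tends to zero at the end, and put $z=\log w$.

\medskip
\emph{Step 1. An energy bound.} Since $x\mapsto x+\nabla\phi(x)$ is injective and maps $B_{3/4}$ into $B_2$,
\begin{equation}\label{eq:trace}
\int_{B_{3/4}}\tr\Phi\,\ud x\le\int_{B_{3/4}}\det(I+\nabla^2\phi)\,\ud x\le C.
\end{equation}
The equation can be written as $\pa_i(a^{ij}\pa_jw)=0$. Test it with $\eta^2/w$, where $\eta\in C_c^\infty(B_{3/4})$ equals $1$ on $B_{5/8}$. The Cauchy-Schwarz inequality gives
\[
\int\eta^2\langle a\nabla z,\nabla z\rangle\le4\int\langle a\nabla\eta,\nabla\eta\rangle.
\]
By \eqref{eq:trace}, we obtain $\int_{B_{5/8}}\langle\Phi\nabla z,\nabla z\rangle\,\ud x\le C$.

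\medskip
\emph{Step 2. Passing to the variable $y=\nabla\phi(x)$.} Let $\tilde z=z\circ\Psi$. Since $\nabla\Psi$ is symmetric and positive definite,
\[
|\nabla\tilde z|^2\le(\operatorname{div}\Psi)\,\big\langle(\nabla^2\phi)^{-1}\nabla z,\nabla z\big\rangle\circ\Psi.
\]
The divergence theorem gives $\int_{B_{1/2}}\operatorname{div}\Psi\,\ud y\le C$. As $\ud y=\det\nabla^2\phi\,\ud x$, it follows that
\[
\int_{B_{1/2}}|\nabla\tilde z|\,\ud y\le C\Big(\int_{B_{5/8}}\langle\Phi\nabla z,\nabla z\rangle\,\ud x\Big)^{1/2}\le C.
\]
Let $\bar z$ be the mean of $\tilde z$ on $B_{1/2}$. By the Poincar\'e inequality,
\begin{equation}\label{eq:poincare}
\int_{B_{1/2}}|\tilde z-\bar z|\,\ud y\le C.
\end{equation}
Since $\tilde z\ge-\log2$ on half of $B_{1/2}$, this implies $\bar z\ge-C$.

\medskip
\emph{Step 3. A measure estimate.} Fix $x_0\in B_{1/16}$ and let $s=w(x_0)$. For $p\in B_{1/16}$ put
\[
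F_p(x)=w(x)+64s\Big(\phi(x)-p\cdot x+\frac12|p|^2\Big).
\]
The expression in parentheses differs from $\frac12|x-p|^2$ by at most $2^{-10}$. Hence $F_p(x_0)\le25s/16$, while $F_p\ge3s$ on $\pa B_{3/8}$. So the minimum of $F_p$ over $\overline B_{3/8}$ is attained at an interior point, and $w\le2s$ at that point. Let
\[
G=\nabla\phi+\frac{\nabla w}{64s},\qquad\Gamma=\{x\in B_{3/8}:\ w(x)\le2s,\ \nabla G(x)\ge0\}.
\]
We have shown that $B_{1/16}\subset G(\Gamma)$. On $\Gamma$,
\[
\tr(\Phi\nabla G)\le2^n\tr(a\nabla G)=2^n\tr(a\nabla^2\phi)\le4^nn\det\nabla^2\phi.
\]
That is, $\tr((\nabla^2\phi)^{-1}\nabla G)\le4^nn$. By the arithmetic-geometric mean inequality, $\det\nabla G\le C\det\nabla^2\phi$ on $\Gamma$. The area formula now yields
\[
|B_{1/16}|\le C\int_\Gamma\det\nabla^2\phi\,\ud x=C|\nabla\phi(\Gamma)|.
\]
Thus $\tilde z\le\log(2s)$ on a subset of $B_{1/2}$ of measure at least $c$. By \eqref{eq:poincare}, $\log(2s)\ge\bar z-C\ge-C$. Hence $s\ge c$.
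\end{proof}

\subsection{Uniqueness of global solutions}

\begin{prop}\label{prop:decay}
For $0<\gamma<2$ there are $\theta\in(0,1/8)$ and $\va_0>0$, depending only on $n$ and $\gamma$, with the following property. If $u_0,u_1$ are convex in $B_R$, $\M u_0=\M u_1$, and $[u_i-q]_R\le\va_0R^2$ for $i=0,1$, then
\[
[u_1-u_0]_{\theta R}\le\frac12\theta^\gamma\,[u_1-u_0]_R.
\]
\end{prop}

\begin{proof}
By scaling, let $R=1$. A harmonic function $H$ in $B_{1/4}$ with $|H|\le2$ satisfies $[H]_\theta\le C\theta^2$ for $\theta<1/8$. Fix $\theta$ so that $C\theta^2<\frac12\theta^\gamma$.

Suppose that no $\va_0$ works. Then there are pairs $u_0^k,u_1^k$ with equal measures such that $[u_i^k-q]_1\to0$ and
\[
[u_1^k-u_0^k]_\theta>\frac12\theta^\gamma N_k,\qquad N_k:=[u_1^k-u_0^k]_1.
\]
In particular $N_k>0$, and $N_k\to0$. After adding affine functions, we have $u_0^k\to q$ uniformly in $B_1$ and $\|u_1^k-u_0^k\|_{L^\infty(B_1)}=N_k$.

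\medskip
\emph{Step 1. Smoothing.} Let $\rho_\sigma$ be a standard mollifier. For fixed $k$ and $i=0,1$, solve
\[
\det\nabla^2v=(\M u_0^k)*\rho_\sigma+\sigma\quad\mbox{in }B_{3/4},\qquad v=u_i^k*\rho_\sigma\quad\mbox{on }\pa B_{3/4}.
\]
By (M4), the solutions are smooth and tend to $u_i^k$ uniformly on $\overline B_{1/2}$ as $\sigma\to0$. We replace $u_i^k$ by these solutions, with $\sigma=\sigma_k$ small enough, and keep the numbers $N_k$. Then $u_0^k$ and $u_1^k$ are smooth on $\overline B_{1/2}$, have the same positive Hessian determinant, and converge uniformly to $q$ there. Moreover, $w_k=(u_1^k-u_0^k)/N_k$ satisfies
\begin{equation}\label{eq:contra}
|w_k|\le2\quad\mbox{in }B_{1/2},\qquad[w_k]_\theta>\frac12\theta^\gamma.
\end{equation}

\medskip
\emph{Step 2. Compactness.} Put
\[
u_t^k=(1-t)u_0^k+tu_1^k,\qquad\phi_k=u_{1/2}^k,\qquad a_k=\int_0^1\cof\nabla^2u_t^k\,\ud t.
\]
Then $a_k^{ij}\pa_{ij}w_k=0$ and $\pa_ia_k^{ij}=0$. We have $\nabla^2u_t^k\le2\nabla^2\phi_k$ for all $t\in[0,1]$, and $\nabla^2u_t^k\ge\frac12\nabla^2\phi_k$ for $t\in[1/4,3/4]$. The map $M\mapsto\cof M$ is monotone on positive definite matrices, because $\langle(\cof M)e,e\rangle$ is, for $|e|=1$, the determinant of the quadratic form $M$ restricted to $e^\perp$. Therefore
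\[
2^{-n}\cof\nabla^2\phi_k\le a_k\le2^n\cof\nabla^2\phi_k.
\]
Let $\va_k=\|\phi_k-q\|_{L^\infty(B_{1/2})}$. For $x_0\in\overline B_{1/4}$ and $32\sqrt{\va_k}\le r\le1/4$, Lemma \ref{lem:osc} applies with
\[
\phi(x)=r^{-2}\big(\phi_k(x_0+rx)-q(x_0)-rx_0\cdot x\big).
\]
It gives $\osc_{B_{r/16}(x_0)}w_k\le(1-c)\osc_{B_r(x_0)}w_k$. Iterating, we find $\kappa=\kappa(n)>0$ such that
\[
|w_k(x)-w_k(x')|\le C\big(|x-x'|+\sqrt{\va_k}\big)^\kappa\quad\mbox{for }x,x'\in\overline B_{1/4}.
\]
Since $\va_k\to0$, the Arzel\`a-Ascoli argument shows that a subsequence of $w_k$ converges uniformly on $\overline B_{1/4}$ to a continuous function $H$.

\medskip
\emph{Step 3. The limit is harmonic.} For $\xi\in\R^n$,
\[
\langle(\cof\nabla^2u_t^k)\xi,\xi\rangle=\det\nabla^2\Big(u_t^k+\frac12(\xi\cdot x)^2\Big)-\det\nabla^2u_t^k.
\]
By (M1), the right-hand side converges weakly to $|\xi|^2\,\ud x$ for each $t$. As in \eqref{eq:trace}, its integral over $B_{1/4}$ is bounded uniformly in $t$ and $k$. Hence $a_k$ is bounded in $L^1(B_{1/4})$ and converges to $I$ weakly in the sense of measures. For $\eta\in C_c^\infty(B_{1/4})$, two integrations by parts give
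\[
0=\int\eta\,a_k^{ij}\pa_{ij}w_k=\int w_k\,a_k^{ij}\pa_{ij}\eta\longrightarrow\int H\Delta\eta.
\]
Thus $H$ is harmonic. By \eqref{eq:contra}, $|H|\le2$ and $[H]_\theta\ge\frac12\theta^\gamma$, contrary to the choice of $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
We may assume $\gamma>0$ and, after a linear change of variables, $A=I$. Proposition \ref{prop:decay} then applies for all large $R$. For such $R$ and every $j\ge1$,
\[
[u_1-u_0]_R\le2^{-j}\theta^{\gamma j}[u_1-u_0]_{\theta^{-j}R}\le K2^{-j}R^\gamma,
\]
where $K$ is independent of $j$. Letting $j\to\infty$ shows that $u_1-u_0$ is affine in $B_R$.
\end{proof}

\section{Global solutions with measure data}\label{sec:global}

\subsection{A stability estimate}

Two properties of $D_\mu$ follow directly from its definition. Testing with $\zeta=(1-|x|)_+$ gives
\begin{equation}\label{eq:mass}
\mu(\tfrac12E)\le C(1+D_\mu(E))|E|.
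\end{equation}
If $B_r\subset E=TB_1\subset B_R$, then $\zeta\circ T^{-1}$ is $r^{-1}$-Lipschitz and vanishes outside $B_R$, and $|\det T|\ge r^n$. Hence
\begin{equation}\label{eq:compare}
D_\mu(E)\le(R/r)^{n+1}D_\mu(B_R).
\end{equation}
Note also that if $\M u=\mu$, then $|\det T|^{-2/n}u(Tx)$ has Monge-Amp\`ere measure $\mu_T$. We set $\beta=1/(n^2+2n+2)$.

\begin{lem}\label{lem:stab}
Let $E=TB_1$ satisfy $D_\mu(E)\le1$, and let $\om\subset B_{1/2}$ be a convex domain. Let $v,\bar v\in C(\overline\om)$ be convex, vanish on $\pa\om$, and satisfy $\M v=\mu_T$ and $\M\bar v=\ud x$ in $\om$. Then
\[
\|v-\bar v\|_{L^\infty(\om)}\le CD_\mu(E)^\beta.
\]
\end{lem}

\begin{proof}
By \eqref{eq:mass} and (M3), there is $C_1=C_1(n)$ such that
\begin{equation}\label{eq:bdry}
|v|,\,|\bar v|\le C_1\dist(\cdot,\pa\om)^{1/n}\le C_1.
\end{equation}
Suppose that $\kappa=\|v-\bar v\|_{L^\infty(\om)}$ is positive and is attained at $x_0$. Let $\tau=\kappa/(4C_1)\le1/4$, and define
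\[
g=\begin{cases}(1+\tau)\bar v-v&\mbox{if }\bar v(x_0)>v(x_0),\\ v-(1-\tau)\bar v&\mbox{if }\bar v(x_0)<v(x_0).\end{cases}
\]
In both cases $g(x_0)\ge3\kappa/4$ and $g\le\max\{|v|,|\bar v|\}$. For $t>0$, apply (M2) on $U_t=\{g>t\}$. In the first case we get $\mu_T(U_t)\ge(1+\tau)^n|U_t|$, and in the second $\mu_T(U_t)\le(1-\tau)^n|U_t|$. Let $\zeta=(g-\kappa/4)_+$, extended by zero outside $\om$. Integration over $t>\kappa/4$ gives
\begin{equation}\label{eq:layer}
\tau\int\zeta\,\ud x\le\Big|\int\zeta\,\ud\mu_T-\int\zeta\,\ud x\Big|.
\end{equation}
By \eqref{eq:bdry}, the set $\{\zeta>0\}$ is at distance at least $c\kappa^n$ from $\pa\om$. By convexity, $|\nabla v|$ and $|\nabla\bar v|$ are at most $C\kappa^{-n}$ on this set. So $\zeta$ is Lipschitz in $\R^n$ with constant $L=C\kappa^{-n}$. Since $\zeta(x_0)\ge\kappa/2$, we have $\int\zeta\,\ud x\ge c\kappa^{n+1}L^{-n}$. Now \eqref{eq:layer} gives $c\kappa^{n+2}L^{-n}\le LD_\mu(E)$, that is, $\kappa^{n^2+2n+2}\le CD_\mu(E)$.
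\end{proof}

The following elementary lemma lets us use one affine function at all scales.

\begin{lem}\label{lem:affine}
Let $\lambda>1$, $s\ge0$ and $R_j=\lambda^jR_0$. Suppose that $w$ is continuous and $[w]_{R_j}\le KR_j^s$ for all integers $0\le j\le N$, where $N=\infty$ is allowed. If $s>1$, or if $s<1$ and $N=\infty$, then there is an affine function $\ell$ such that $|w-\ell|\le C(\lambda,s)KR_j^s$ in $B_{R_j}$ for all these $j$.
\end{lem}

\begin{proof}
Let $b_j$ be the gradient of a best affine approximation to $w$ in $B_{R_j}$. Then $|w(x)-w(0)-b_j\cdot x|\le2KR_j^s$ in $B_{R_j}$, and so $|b_{j+1}-b_j|\le C(\lambda,s)KR_j^{s-1}$. Take $\ell(x)=w(0)+b\cdot x$, with $b=b_0$ if $s>1$ and $b=\lim b_j$ if $s<1$.
\end{proof}

In the rest of this section $\alpha$ is the exponent in (H1), and
\begin{equation}\label{eq:gamma}
\tau=\alpha\beta/9,\qquad\gamma=2-2\tau\in(1,2).
\end{equation}

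\subsection{Asymptotic behavior at infinity}

\begin{prop}\label{prop:asym}
Assume (H1) and (H2). Then every solution of \eqref{eq:main} satisfies \eqref{eq:asym} for some $A\in\A$.
\end{prop}

\begin{proof}
Below, $j$ is a sufficiently large integer, and the constants $c_u,C_u$ may depend on $u$ and $\mu$.

\medskip
\emph{Step 1. Condition (H2) applies to the sublevel sets.} By (H1), $\mu\ne0$, so $\pa u(\R^n)$ has positive measure and its convex hull has an interior point $p$. Subtracting $u(0)+p\cdot x$ from $u$, we may assume that
\[
u(0)=0,\qquad u(x)\ge c_u|x|-C_u.
\]
The convex sets $S_j=\{u<2^j\}$ contain the origin, increase to $\R^n$, and lie in $B_{C_u2^j}$. By convexity, $S_{j+1}\subset2S_j$. John's lemma provides ellipsoids $E_j=T_jB_1$ with
\[
\frac1{2\sqrt n}E_j\subset S_j-S_j\subset\frac12E_j.
\]
Consequently $r(E_j)\to\infty$ and
\begin{equation}\label{eq:john}
S_j\subset\tfrac12E_j,\qquad|E_j|\le C|S_j|,\qquad E_j\subset B_{C_u2^j},\qquad cE_j\subset E_{j+1}\subset CE_j.
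\end{equation}
Lengthening the axes of $E_j$ if necessary, we find an ellipsoid $E_j'$ such that
\[
E_j\subset E_j'\subset B_{C_u2^j},\qquad|E_j'|=\max\{|E_j|,2^{jn/2}\}.
\]
Condition (H2) applies to $E_j'$, so \eqref{eq:mass} gives $\mu(S_j)\le C|E_j'|$. By (M3), applied to $u-2^j$ at the origin,
\[
2^{jn}\le C|S_j|\,\mu(S_j)\le C|E_j|\max\{|E_j|,2^{jn/2}\}.
\]
Hence $|E_j|\ge c2^{jn/2}$. Therefore (H2) applies to $E_j$ itself, and
\[
D_j:=D_\mu(E_j)\to0.
\]

\medskip
\emph{Step 2. Approximation by quadratic polynomials.} Put
\[
d_j=|\det T_j|^{2/n},\qquad\om_j=T_j^{-1}S_j,\qquad v_j(x)=d_j^{-1}\big(u(T_jx)-2^j\big).
\]
Let $\bar v_j$ solve $\M\bar v_j=\ud x$ in $\om_j$ with zero boundary values. By Lemma \ref{lem:stab}, $|v_j-\bar v_j|\le CD_j^\beta$. Since $\om_j\subset B_{1/2}$ is convex and $|\om_j|\ge c$, it contains a ball of radius $c$. Hence $-C\le\min\bar v_j\le-c$, and the same bounds hold for $\min v_j$. For large $j$ we have $\min u\ge-2^j$, which means that $\min v_j\ge2v_j(0)$. It follows that
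\[
c\le-v_j(0)=2^j/d_j\le C.
\]
By \eqref{eq:mass} and (M3), $\dist(0,\pa\om_j)\ge c$.

Let $Q_j$ be the polynomial for which $d_j^{-1}(Q_j(T_jx)-2^j)$ is the second order Taylor polynomial of $\bar v_j$ at the origin. Then $A_j=\nabla^2Q_j$ belongs to $\A$. By (M5),
\begin{gather}
c2^jI\le T_j^tA_jT_j\le C2^jI,\label{eq:shape}\\
|u-Q_j|\le C2^j(r^3+D_j^\beta)\quad\mbox{in }r\overline{E_j},\quad0<r\le c.\label{eq:taylor}
\end{gather}

\medskip
\emph{Step 3. Comparison of consecutive scales.} Let
\[
\omega_j=\max\{D_j,D_{j+1},2^{-j}\}^{\beta/3},
\]
so that $\omega_j\to0$. By \eqref{eq:john} and \eqref{eq:taylor}, $|Q_{j+1}-Q_j|\le C2^j\omega_j^3$ in $\omega_j\overline{E_j}$. Evaluating at $0$ and at $\pm\omega_jT_je$, where $|e|=1$, we get
\[
|e^tT_j^t(A_{j+1}-A_j)T_je|\le C2^j\omega_j.
\]
In view of \eqref{eq:shape}, this implies
\begin{equation}\label{eq:drift}
(1-C\omega_j)A_j\le A_{j+1}\le(1+C\omega_j)A_j.
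\end{equation}

\medskip
\emph{Step 4. Convergence.} Since $\omega_j\to0$, \eqref{eq:drift} shows that all eigenvalues of $A_j$ are $2^{o(j)}$. By \eqref{eq:shape}, all semi-axes of $E_j$ are $2^{j/2+o(j)}$. Now \eqref{eq:compare} and (H1) give $D_j\le2^{-\alpha j/2+o(j)}$, and so $\omega_j\le2^{-\tau j}$ for large $j$. Using \eqref{eq:drift} again, we see that $A_j$ converges to some $A\in\A$, with $|A_j-A|\le C_u2^{-\tau j}$. By \eqref{eq:shape}, $E_j\supset B_{c_u2^{j/2}}$.

Take $r=2^{-\tau j}$ in \eqref{eq:taylor}, and let $R_j=c_u2^{(1/2-\tau)j}$. Then
\[
[u-q_A]_{R_j}\le C2^{j-3\tau j}+C_u2^{-\tau j}R_j^2\le C_u2^{-\tau j}R_j^2\le C_uR_j^\gamma.
\]
As $\gamma>1$, Lemma \ref{lem:affine} gives \eqref{eq:asym}.
\end{proof}

\subsection{Existence}

Let $\theta$ and $\va_0$ be given by Proposition \ref{prop:decay} for the exponent $\gamma$ in \eqref{eq:gamma}. Let $v_R$ be the solution of
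\begin{equation}\label{eq:vR}
\M v_R=\mu\quad\mbox{in }B_R,\qquad v_R=q\quad\mbox{on }\pa B_R.
\end{equation}
Under (H1), Lemma \ref{lem:stab} with $T=2RI$ gives a constant $K_0$ such that
\begin{equation}\label{eq:vRbound}
\|v_R-q\|_{L^\infty(B_R)}\le CR^2D_\mu(B_{2R})^\beta\le K_0R^\gamma
\end{equation}
for all large $R$. Suppose that $R$ is large, $\M u=\mu$ in $B_R$, and $[u-q]_R\le\va_0R^2$. Applying Proposition \ref{prop:decay} to $u$ and $v_R$, and using the triangle inequality, we obtain
\begin{equation}\label{eq:step}
[u-q]_{\theta R}\le\frac12\theta^\gamma[u-q]_R+2\|v_R-q\|_{L^\infty(B_R)}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Part (a) of the Liouville property is Proposition \ref{prop:asym}, and the uniqueness in (b) is Theorem \ref{thm:unique}. It remains to prove existence under (H1). Let $T=A^{-1/2}$. By \eqref{eq:compare}, $\mu_T$ also satisfies (H1), so we may assume that $A=I$.

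Let $K=4\theta^{-\gamma}K_0$. Choose $R_0$ so large that \eqref{eq:vRbound} and \eqref{eq:step} are available for $R\ge R_0$, and that $KR_0^\gamma\le\va_0R_0^2$. Put $R_j=\theta^{-j}R_0$ and $u_N=v_{R_N}$. We claim that
\[
[u_N-q]_{R_j}\le KR_j^\gamma\quad\mbox{for }0\le j\le N.
\]
For $j=N$ this follows from \eqref{eq:vRbound}. If it holds for some $j\ge1$, then \eqref{eq:step} applies at $R=R_j$ and gives
\[
[u_N-q]_{R_{j-1}}\le\frac12KR_{j-1}^\gamma+2K_0R_j^\gamma=KR_{j-1}^\gamma.
\]
This proves the claim. By Lemma \ref{lem:affine}, there are affine functions $\ell_N$ such that $|u_N-\ell_N-q|\le K'R_j^\gamma$ in $B_{R_j}$ for $0\le j\le N$, with $K'$ independent of $j$ and $N$. A subsequence of the convex functions $u_N-\ell_N$ therefore converges locally uniformly in $\R^n$. The limit satisfies \eqref{eq:asym}, and it solves \eqref{eq:main} by (M1).
\end{proof}

\section{Isolated and line singularities}\label{sec:sing}

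\subsection{Perturbations of infinite mass}

For the rate in Theorem \ref{thm:growth}(ii) we need a better bound than \eqref{eq:vRbound}. The following lemma is a special case of the extremal Alexandrov estimates of Jin, Tu and Xiong \cite{JTX1}; see also \cite{JTX2}. We include a short proof, which uses their extremal functions.

\begin{lem}\label{lem:JTX}
If $n\ge3$, the solution of \eqref{eq:vR} satisfies $|v_R-q|\le Cm(R)^{2/n}$ in $B_R$.
\end{lem}

\begin{proof}
Take any $\rho$ with $|B_\rho|>m(R)$, and let
\[
W^\pm(x)=\int_0^{|x|}(t^n\pm\rho^n)_+^{1/n}\,\ud t.
\]
Then $\M W^+=\ud x+|B_\rho|\delta_0$ and $\M W^-=\chi_{\R^n\setminus B_\rho}\ud x$. Since $n\ge3$, we have $|W^\pm-q|\le C_0\rho^2$ in $\R^n$ with $C_0=C_0(n)$. It suffices to show that $|v_R-q|\le C_0\rho^2$. For a point $x_0$, denote by $\ell_0$ the tangent plane of $q$ at $x_0$.

Suppose that $v_R(x_0)<q(x_0)-C_0\rho^2$. The function $W=\ell_0+W^+(\cdot-x_0)-C_0\rho^2$ lies below $q$, and $x_0\in U:=\{v_R<W\}$. By (M2), $\mu(U)\ge|U|+|B_\rho|$, which contradicts the choice of $\rho$.

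Suppose next that $h=\max(v_R-q)>C_0\rho^2$, and let $x_0$ be a maximum point. Since $q+h$ touches $v_R$ from above at $x_0$, convexity gives $v_R\ge\ell_0+h$. The function $W=\ell_0+W^-(\cdot-x_0)+C_0\rho^2$ lies above $q$, and $W<v_R$ in $B_\rho(x_0)\cap\overline B_R$. Hence $B_\rho(x_0)$ does not meet $\pa B_R$, and it is contained in $U:=\{v_R>W\}$. By (M2), $\mu(U)\le|U|-|B_\rho|$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
(i) The test functions in the definition of $D_\mu$ are bounded by $1$, so
\[
D_\mu(E)\le Cm(\diam E)/|E|.
\]
If $m(R)=o(R^{n/2})$, this gives (H1) with $\alpha=1$. It also gives (H2), because $(\diam E_j)^{n/2}=O(|E_j|)$ for the ellipsoids in that condition. Theorem \ref{thm:general} therefore applies.

(ii) By (i), $u$ satisfies \eqref{eq:asym} with $\gamma$ as in \eqref{eq:gamma}. The assumption on $m$ is preserved by unimodular linear maps, so we may take $A=I$. In this proof $K$ denotes constants depending on $u$ and $\mu$. By \eqref{eq:step} and Lemma \ref{lem:JTX},
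\[
[u-q]_{\theta R}\le\frac12\theta^\gamma[u-q]_R+KR^{2s/n}
\]
for all large $R$. Iterating $j$ times gives
\[
[u-q]_R\le2^{-j}\theta^{\gamma j}[u-q]_{\theta^{-j}R}+KR^{2s/n}\sum_{i=1}^j2^{-i}\theta^{i(\gamma-2s/n)}.
\]
The first term tends to zero as $j\to\infty$, by \eqref{eq:asym}. The sum is bounded, since $2s/n<1<\gamma$. Thus $[u-q]_R\le KR^{2s/n}$, and Lemma \ref{lem:affine} gives the expansion.

For the last assertion, let $0<s<n/2$, $P_j=2^je_1$ and $\mu=\ud x+\sum_{j\ge1}2^{js}\delta_{P_j}$. Then $m(R)=O(R^s)$, and solutions exist by (i). If $Q=q_A+\ell$ and $|u-Q|\le h$ in $B_{\sqrt h}(P_j)$, convexity gives $\diam\pa u(P_j)\le C(A)\sqrt h$. Hence $2^{js}\le C(A)h^{n/2}$. If $u-Q$ were $o(|x|^{2s/n})$, we could take $h=o(2^{2js/n})$, which is impossible.
\end{proof}

\subsection{Evenly spread singularities}

\begin{proof}[Proof of Corollary \ref{cor:examples}]
Let $E=TB_1$ and $r=r(E)$. In both cases we show that $D_\mu(E)=O(r^{-\alpha})$ as $r\to\infty$, for some $\alpha>0$. This implies (H1) and (H2).

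Suppose that $\R^n$ is partitioned into tiles $Y$, and that for some $\eta\le1$ every tile meeting $E$ satisfies
\begin{equation}\label{eq:tiles}
\diam(T^{-1}Y)\le\eta,\qquad|\mu(Y)-|Y||\le\eta|Y|.
\end{equation}
These tiles lie in $2E$. On each of them a test function $\zeta\circ T^{-1}$ is bounded by $1$ and oscillates by at most $\eta$. Summing over the tiles, we obtain $D_\mu(E)\le C\eta$.

(i) Use lattice cubes of side $\lfloor\sqrt r\rfloor$. Then \eqref{eq:tiles} holds with $\eta=O(r^{-1/2}+r^{-n\sigma/2})$.

(ii) Since $D_{(1-t)\ud x+t\Pi}=tD_\Pi$, we may take $\mu=\Pi$. Consider the parallelepipeds $Y=z+L[0,1)^n$, with $z\in\Z^n$ and $L$ an invertible integer matrix, such that $Y\subset B_{|Y|^3}$. At most $CN^{3n(n+1)}$ of them have volume $N$. For each of these, Chernoff's bound gives
\[
\mathbb P\big(|\Pi(Y)-N|>N^{2/3}\big)\le2e^{-cN^{1/3}}.
\]
By the Borel-Cantelli lemma, almost surely $|\Pi(Y)-|Y||\le|Y|^{2/3}$ for all such $Y$ of sufficiently large volume.

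Given $E$ with $r$ large, let $L$ be obtained by rounding the entries of $r^{-1/2}T$ to integers. Since $\|T^{-1}\|=1/r$, we have $\|r^{1/2}T^{-1}L-I\|\le Cr^{-1/2}$. The tiles $Y=Lz+L[0,1)^n$, $z\in\Z^n$, therefore satisfy
\[
\diam(T^{-1}Y)\le Cr^{-1/2},\qquad|Y|\ge cr^{-n/2}|E|\ge c|E|^{1/2}\ge cr.
\]
As $r\ge1$, we have $\diam E\le C|E|\le C|Y|^2$. So for large $r$ the tiles meeting $E$ lie in $B_{|Y|^3}$, and \eqref{eq:tiles} holds with $\eta=Cr^{-1/3}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:flat}]
After a translation, $0\in V$. A cube of side $\rho$ meets $V$ in a set of $\mathcal H^k$ measure at most $C\rho^k$. By Corollary \ref{cor:examples}(i), $u$ satisfies \eqref{eq:asym} for some $A\in\A$ and $\gamma<2$. The Gram-Schmidt process for the inner product defined by $A$ gives a matrix $T$ with
\[
T^tAT=I,\qquad\det T=1,\qquad T(\R^k\times\{0\})=V.
\]
Then $\tilde u(x)=u(Tx)$ satisfies $\tilde u=q+O(|x|^\gamma)$ and $\M\tilde u=\ud x+\tilde a\,\mathcal H^k|_{\R^k\times\{0\}}$ for some $\tilde a\ge0$.

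The subdifferential of $u_c$ is the product of those of its two summands, and $\pa u_c(x',0)$ is an $(n-k)$-dimensional ball of radius $c^{1/(n-k)}$. Hence $\M u_c=\M\tilde u$ when $c$ is $\tilde a$ divided by the volume of the unit ball of $\R^{n-k}$. Moreover, $0\le u_c-q\le c^{1/(n-k)}|x|$. By Theorem \ref{thm:unique}, $\tilde u-u_c$ is affine.
\end{proof}

\subsection{Optimality of the growth condition}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
We separate variables in a partial Legendre transform. Write $x=(t,y)\in\R\times\R^{n-1}$, and let $l=2(n-1)/(n-2)$. Since $(l-2)(n-1)=l$, a positive multiple $\psi$ of $|y|^l$ satisfies $\det\nabla^2\psi=\psi$ in $\R^{n-1}$. Let $g$ solve
\[
g''=-g^{n-1},\qquad g(0)=1,\qquad g'(0)=0.
\]
On $[-1,1]$, $g$ is even and strictly concave, and $g\ge1/2$. Define
\[
u(t,y)=\max_{|p|\le1}\big\{pt+g(p)\psi(y)\big\}.
\]
Then $u$ is convex and $u(t,0)=|t|$. Away from the origin the maximizer $p$ is unique, so $u$ is differentiable there, with $\nabla u=(p,g(p)\nabla\psi(y))$.

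In the open set $U=\{|t|<|g'(1)|\psi(y)\}$, the maximizer is determined by $t=-g'(p)\psi(y)$. The map $(p,y)\mapsto(t,y)$ has Jacobian $-g''\psi$, and the map $(p,y)\mapsto\nabla u$ has Jacobian $g^{n-1}\det\nabla^2\psi$. These are equal and positive, so $\det\nabla^2u=1$ in $U$. At points outside $U$ other than the origin, $p=\pm1$. Also $\pa u(0)\subset\R\times\{0\}$, because $u(0,y)=\psi(y)$. Thus $\pa u(\R^n\setminus U)$ is a null set, and $\M u=\chi_U\,\ud x$. Finally,
\[
m(R)=|B_R\setminus U|\le CR^{1+(n-1)/l}=CR^{n/2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
Choose $a\in(1,2)$ with $an/2\le s$, and define $b>2$ by $1/a+(n-1)/b=n/2$. Let
\[
T=\mathrm{diag}(2^{1/a},2^{1/b},\dots,2^{1/b}),
\]
so that $\det T=2^{n/2}$. In this proof, constants may depend on $a$.

\medskip
\emph{Step 1. A self-similar subsolution.} The function $F(x)=\sqrt{1+(|x|-1)_+^2}-1$ is convex, vanishes in $B_1$, and is at most $|x|$. For $|x|>1$ it is smooth, with positive definite Hessian. Put
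\[
\underline u(x)=K\sum_{j\in\Z}2^jF(T^{-j}x).
\]
On a bounded set, the terms vanish for large positive $j$ and are $O(2^{j(1-1/a)})$ as $j\to-\infty$. So $\underline u$ is a finite nonnegative convex function, and $\underline u(Tx)=2\underline u(x)$. For every $x\ne0$ there is $j$ with $2\le|T^{-j}x|\le4$. The $j$-th term has Hessian determinant $K^n(\det\nabla^2F)(T^{-j}x)$, and all other terms are convex. Hence $\M\underline u\ge\ud x$ if $K$ is large enough.

\medskip
\emph{Step 2. Concentrating the excess mass at points.} We use the obstacle construction of Mooney and Rakshit \cite[Proposition 2.1]{MR}. Let
\[
Z=\{T^jz:\ j\ge0,\ z\in\{-1,1\}^n\},\qquad H_j=T^j[-1,1]^n.
\]
The set $Z$ has no accumulation point, and the boxes $H_j$ increase to $\R^n$. Let $\mathcal F$ be the family of convex functions $v$ on $\R^n$ with $\M v\ge\ud x$ and $v\le\underline u$ on $Z$. It contains $\underline u$. The vertices of $H_j$ belong to $Z$, so every $v\in\mathcal F$ is at most $C2^j$ on $H_j$. Thus $u=\sup\mathcal F$ is convex, and
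\begin{equation}\label{eq:box}
0\le u\le C2^j\quad\mbox{on }H_j,\quad j\ge0.
\end{equation}
The family $\mathcal F$ is closed under taking the maximum of two members. Hence $u$ is the locally uniform limit of an increasing sequence in $\mathcal F$, and $u\in\mathcal F$ by (M1).

Let $B$ be a ball whose closure misses $Z$, and solve $\M v=\ud x$ in $B$ with $v=u$ on $\pa B$. By comparison, $v\ge u$ in $B$. Extend $v$ by $u$ outside $B$. The extension is convex, since it is continuous, locally convex off $\pa B$, and supported at each point of $\pa B$ by the supporting planes of $u$. As $|\pa B|=0$, it belongs to $\mathcal F$, and so $v=u$. We conclude that
\[
\M u=\ud x+\sum_{P\in Z}a_P\delta_P,\qquad a_P\ge0.
\]

\medskip
\emph{Step 3. Growth.} By \eqref{eq:box}, the convex functions $2^{-j}u(T^jx)$ are uniformly bounded on $H_1$, whose interior contains $H_0$. Their Monge-Amp\`ere masses on $H_0$ are therefore uniformly bounded. Scaling back gives $\M u(H_j)\le C2^{jn/2}$. A point $T^jz\in Z$ has norm at least $2^{j/a}$. So for $R>1$ the set $Z\cap B_R$ lies in $H_j$, where $j$ is the largest integer with $2^{j/a}<R$. It follows that $m(R)\le CR^{an/2}\le CR^s$. On the other hand, \eqref{eq:box} gives $0\le u(te_1)\le C(1+|t|^a)$, and $a<2$.
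\end{proof}

\end{document}
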